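\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{LM}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{df}{Definition}[section]
\newtheorem*{thmA}{Theorem \ref{main}}
\newtheorem*{corA}{Corollary \ref{depth}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
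\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\gr}{gr}

\title{Galois periods and $L$-sheaves for general linear groups over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E/F$ be a quadratic extension of $p$-adic fields. The categorical local Langlands correspondence attaches to each smooth representation of $GL_n(E)$ a complex of sheaves on the stack of Langlands parameters. We prove that the right adjoint of this functor takes the direct image of the structure sheaf of the stack of unitary parameters to the Schwartz space of $GL_n(E)/GL_n(F)$. For this symmetric space, this is the part of the period conjecture of Ben-Zvi, Sakellaridis and Venkatesh which concerns representations of $GL_n(E)$. There is no restriction on the depth, on the ramification of $E/F$, or on $p$.
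\end{abstract}

\section*{Introduction}

Let $E/F$ be a quadratic extension of $p$-adic fields. Put $G=GL_n(E)$, $H=GL_n(F)$ and $X=G/H$. A smooth representation of $G$ is called distinguished when it carries a nonzero $H$-invariant linear form. These forms, and their higher analogues $\Ext^i_H(\pi,\C)$, are all determined by one representation of $G$, the Schwartz space $C_c^\infty(X)$.

Let $\cL$ be the stack of $n$-dimensional Weil--Deligne representations of $E$. Let $\cL^+$ be the stack of those equipped with a conjugate-orthogonal form, and $f:\cL^+\to\cL$ the forgetful map. Then $\cL^+$ is the stack of parameters of the quasi-split unitary group, and $f$ is base change, stable for odd $n$ and unstable for even $n$. Ben-Zvi, Chen, Helm and Nadler \cite{BCHN} constructed a fully faithful functor $\A$ from the derived category of smooth representations of $G$ to ind-coherent sheaves on $\cL$. We show that $C_c^\infty(X)$ can be read off from $f$.

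\begin{thmA}
For every complex $\pi$ of smooth representations of $G$ there is an isomorphism, natural in $\pi$,
$$\RHom_{\cL}\big(\A(\pi),f_*\cO_{\cL^+}\big)\simeq \RHom_G\big(\pi,C_c^\infty(X)\big).$$
\end{thmA}

The link between distinction and unitary base change goes back to a conjecture of Flicker and Rallis \cite{Fl}. For discrete series, the description of distinction in terms of parameters follows from \cite{Ka}, \cite{AKT}, \cite{AR} and \cite{Hen}, and the generic case was reduced to this one in \cite{Ma}. Beuzart-Plessis \cite{BP} described $L^2(X)$ in terms of base change, and Prasad \cite{Pr} proposed a multiplicity formula for all Galois pairs in terms of the geometry of the base change map.

Ben-Zvi, Sakellaridis and Venkatesh \cite{BSV} expect such statements to come from an isomorphism between a period sheaf and an $L$-sheaf. Takaya and Lin \cite{TL} formulated this conjecture over a $p$-adic field, in the framework of \cite{FS}. They proved it for the Iwasawa--Tate period, and for the Hecke period of $GL_2$ assuming the categorical correspondence. For Galois pairs they showed that it implies cases of Prasad's formula. In our situation the $L$-sheaf is $f_*\cO_{\cL^+}$, and the period sheaf is a sheaf on $\mathrm{Bun}_G$ whose restriction to the trivial stratum is $C_c^\infty(X)$. Theorem \ref{main} is thus the restriction of the conjecture to that stratum, with $\A$ as the correspondence. We prove nothing about the other strata.

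For the Iwahori block, there is a related theorem of Shtotland \cite{Sh}, who describes the module of $GL_{2n}/Sp_{2n}$ by equivariant $K$-theory, and Broussous \cite{Br} has given a criterion for distinction by unramified Galois involutions. Our method treats all blocks together, and shows that depth plays no role.

\begin{corA}
Consider the Bernstein block of $\rho\times\dots\times\rho$ ($m$ factors), where $\rho$ is cuspidal and conjugate self-dual. As a module over the affine Hecke algebra, the corresponding component of $C_c^\infty(X)$ depends only on $m$, on the parameter of this algebra, and on the number ($0$, $1$ or $2$) of distinguished unramified twists of $\rho$.
\end{corA}

In each block, Theorem \ref{main} compares two modules over an affine Hecke algebra. We do not construct a map between them directly. Mackey theory filters the first one by the orbits of a parabolic subgroup on $X$, for which we use \cite{JLR} and \cite{Ma}. The second one is filtered by the position of a flag relative to its orthogonal. The two filtrations have the same graded pieces, indexed by involutions, and the simple reflections move these pieces in the same way. Our main point is that these properties determine the module.

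Several ideas come from elsewhere. Computing an $L$-sheaf through a stratification and weights is done in \cite{FW} and \cite{TL}. Recovering a Schwartz space from a Weyl group action on its generic part is the principle of the Paley--Wiener theorem of \cite{DHS}. The combinatorics of involutions is that of \cite{LV}.

Section 1 recalls the Hecke algebras and the functor $\A$, and defines modules of Galois type. Sections 2 and 3 show that our two modules are of Galois type. Section 4 proves that such a module is unique.

\section{Preliminaries}

\subsection{Notations and definitions}

Representations are smooth and complex, and cuspidal representations are irreducible. Parabolic induction $i_Q$ and Jacquet functors $r_Q$ are normalized. Standard parabolic subgroups $Q$ are block upper triangular, and $Q^-$ is the opposite of $Q$. A bar denotes Galois conjugation. We put $\nu=|\det|_E$ and $\pi^*=\bar\pi^\vee$. Weil--Deligne representations $(r,N)$ satisfy $r(w)Nr(w)^{-1}=|w|N$, and $\varphi_\pi$ is the parameter of $\pi$.

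By \cite{Fl}, an irreducible distinguished $\pi$ satisfies $\pi\simeq\pi^*$, and its invariant form is unique up to scalars. We also use the following result of \cite{Ka}, \cite{AKT}, \cite{AR} and \cite{Hen}, in the language of \cite[\S 7]{GGP}.

\begin{thm}\label{ds}
An essentially square-integrable representation of $GL_d(E)$ is distinguished if and only if its parameter is conjugate-orthogonal.
\end{thm}

Let $\cD$ be the set of distinguished cuspidal representations of all the groups $GL_d(E)$. They are unitary. For a cuspidal $\sigma=\sigma^*$, let $St(\sigma)$ be the irreducible quotient of $\sigma\nu^{-1/2}\times\sigma\nu^{1/2}$. Its parameter has the sign opposite to that of $\varphi_\sigma$. Hence $St(\sigma)$ is distinguished exactly when $\sigma\notin\cD$.

\subsection{Bernstein blocks and Hecke algebras}

Fix a Bernstein block of $G$, and let $n_1\leq\dots\leq n_m$ be the sizes of its cuspidal factors. Let $P$ be the standard parabolic subgroup of this type, with Levi subgroup $M$. Put
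$$W=\{w\in\mathfrak{S}_m:\ n_{w(i)}=n_i \text{ for all } i\}.$$
This is a product of symmetric groups, one for each size. Let $T$ be the variety of tuples $(\rho_1,\dots,\rho_m)$ of cuspidal representations of the $GL_{n_i}(E)$ such that $\rho_1\times\dots\times\rho_m$ lies in the block. It is a finite union of tori, on which $W$ acts. We put $R=\cO(T)$, with total ring of fractions $\cK$. For a simple reflection $s=(i,i+1)$ of $W$, we let $P_s\supset P$ be the parabolic subgroup obtained by merging the blocks $i$ and $i+1$.

Each inertial class $\fc$ of cuspidal representations has a coordinate $\xi:\fc\simeq\C^\times$ with $\xi(\rho\nu^z)=q_\fc^{-z}\xi(\rho)$, where $q_\fc>1$. We say that $\rho$ and $\rho'$ are linked if $\rho'=\rho\nu^{\pm1}$. For $s=(i,i+1)$ we define $\delta_s\in R$ and $\Phi_s\in R\,s$ as follows. On the components of $T$ where $\rho_i$ and $\rho_{i+1}$ lie in the same class $\fc$, we put
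$$y=\frac{\xi(\rho_i)}{\xi(\rho_{i+1})},\qquad \delta_s=1-y,\qquad \Phi_s=\frac{1-q_\fc y}{1-q_\fc}\,s.$$
On the other components, $\delta_s=1$ and $\Phi_s=s$. The function $\Phi_s^2\in R$ vanishes exactly where $\rho_i$ and $\rho_{i+1}$ are linked, and it equals $1$ where $\rho_i=\rho_{i+1}$.

Let $\cH$ be the subalgebra of $\cK\rtimes W$ generated by $R$ and the elements
$$\tau_s=\delta_s^{-1}(\Phi_s-1).$$
Its corner at a component of $T$ is a product of affine Hecke algebras of type $A$, in Bernstein's presentation. The ring $R^W$ is central, and $\cH_s=R\oplus R\tau_s$ is a subalgebra. The Bernstein basis shows that $\cH\cap\cK=R$ and $\cH\cap\cK s=R\Phi_s$.

\begin{LM}\label{hecke}
\begin{enumerate}
\item An $\cH_s$-module killed by $\delta_s$ is zero.
\item An algebra homomorphism $\cH_s\to\cH$ which is the identity on $R$ has image $\cH_s$.
\end{enumerate}
\end{LM}

\begin{proof}
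In (1) we may work on the components where $\delta_s=1-y$. There $s(\delta_s)=-y^{-1}\delta_s$ and $\tau_s\delta_s-s(\delta_s)\tau_s=-1-y^{-1}$. On the module, the left side of the last identity acts by $0$ and the right side by $-2$.

In (2), the image of $\Phi_s$ is $u\Phi_s$ with $u\in R$. Squaring gives $u\,s(u)=1$. The image of $\tau_s$ is then $u\tau_s+\delta_s^{-1}(u-1)$, and the second term lies in $\cH\cap\cK=R$.
\end{proof}

Let $\Sigma$ be the sum of the components of the Gelfand--Graev representation of $M$ along $T$. It is a progenerator of these cuspidal blocks, with $\End_M(\Sigma)=R$. Then $\Pi=i_P\Sigma$ is a progenerator of our block. Bernstein's second adjointness \cite{Be} gives
$$\Hom_G(\Pi,\pi)=\Hom_M(\Sigma,r_{P^-}\pi).$$
If $L$ is the Levi subgroup of $P_s$, we put $\Pi_L=i_{P\cap L}^L\Sigma$.

\subsection{Stacks of parameters and the functor $\A$}

Stacks are derived and defined over $\C$, and functors on sheaves are derived \cite{GR}. Let $A$ be an algebraic group with an action of $\mathrm{Gal}(E/F)$, and $Y$ a smooth variety with an action of $A\rtimes\mathrm{Gal}(E/F)$. We write $\Par(Y/A)$ for the stack of pairs formed by a parameter $WD_F\to A\rtimes\mathrm{Gal}(E/F)$ and a point of $Y$ which it fixes.

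This is a mapping stack (see \cite{TL}). It therefore commutes with fibre products, and its tangent complex is the Weil--Deligne cohomology $R\Gamma(WD_F,-)$ of that of $Y/A$. The stack $\Par(pt/A)$ is the derived fixed locus of Frobenius on the smooth stack of pairs $(r|_{I_F},N)$. So it is quasi-smooth, and its dualizing complex $\omega$ is isomorphic to $\cO$ (compare \cite{BCHN}). If $A$ is reductive, it is classical and reduced \cite{DHKM}.

Let $\hat G=GL_n(\C)$. Let $\hat G\times\hat G$ act on $\hat X=GL_n(\C)$ by $(g,g')\cdot b=g\,b\,{}^tg'$. The Galois group exchanges the two factors and transposes $\hat X$. Thus $\hat X$ is the set of nondegenerate tensors in the Asai representation, and
$$\cL=\Par\big(pt/(\hat G\times\hat G)\big),\qquad \cL^+=\Par\big(\hat X/(\hat G\times\hat G)\big).$$
Since $\hat X$ is homogeneous with reductive stabilizer, $f$ is affine, $\cL^+$ is reduced, and $\omega_{\cL^+}\simeq\cO$.

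Let $Q$ be $P$ or some $P_s$, with Levi subgroup $L$. Let $\hat Q\subset\hat G$ be the block \emph{lower} triangular subgroup of the same type. We denote by $\cL_L$ the union of the components of the stack of parameters of $L$ which contain $\oplus_i\varphi_{\rho_i}$ for some point of $T$. Let $\cL_Q$ be the part of $\Par(pt/(\hat Q\times\hat Q))$ lying over $\cL_L$. For example, $\cL_P$ classifies decreasing filtrations $V=V^1\supset V^2\supset\dots$ such that $V^i/V^{i+1}\simeq\varphi_{\rho_i}$, with $(\rho_i)\in T$. This is the ordering for which the Gelfand--Graev representation corresponds to $\cO_\cL$.

There are maps $\alpha:\cL_Q\to\cL_L$ and $\beta:\cL_Q\to\cL$, and $\beta$ is proper. We put $\Eis_Q=\beta_*\alpha^*$. The coherent Springer sheaf of the block is $\cS=\Eis_P(\cO)$, and $R=\Gamma(\cL_M,\cO)$ acts on it. If $\cS_L$ is the analogous sheaf on $\cL_L$, base change gives $\cS=\Eis_Q(\cS_L)$.

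\begin{thm}[\cite{BK}, \cite{Hei}; \cite{BCHN}, \cite{HSX}]\label{llc}
The algebras $\End_G(\Pi)^{op}$ and $\End(\cS)^{op}$ are isomorphic to $\cH$, by isomorphisms which are the identity on $R$. One has $\Ext^j(\cS,\cS)=0$ for $j\neq0$. The same holds for $\Pi_L$, $\cS_L$ and $\cH_s$ when $Q=P_s$.
\end{thm}

These references work with one component of $T$. The summands attached to the different components are isomorphic, through intertwining operators for $\Pi$ and through the decomposition by inertial classes for $\cS$. This gives the form stated here.

On our block the functor $\A$ is
$$\A(\pi)=\cS\otimes^{L}_{\cH}\Hom_G(\Pi,\pi).$$
Our proofs apply to any choice of the isomorphisms in Theorem \ref{llc}. By Lemma \ref{hecke}(2), the endomorphisms induced from $\Pi_L$, and those induced from $\cS_L$, form exactly the subalgebra $\cH_s$.

\subsection{Modules of Galois type}

Let $I=\{w\in W:w^2=1\}$, with the Bruhat order. A subset $U\subset I$ is called upper if $w\in U$ and $u\geq w$ imply $u\in U$. We put $U(w)=\{u\in I:u\geq w\}$. For $w\in I$ let
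$$T_w=\{(\rho_i)\in T:\ \rho_{w(i)}=\rho_i^*\text{ for all }i,\text{ and }\rho_i\in\cD\text{ if }w(i)=i\}.$$
It is a disjoint union of tori, possibly empty, of dimension the number of transpositions in $w$.

Suppose that $s=(i,i+1)$ and $sw<w$. If $w(i)\neq i+1$, we call $(s,w)$ a complex pair and put $w'=sws$. If $w(i)=i+1$, we call it a real pair and put $w'=sw$. In both cases $w'\in I$ is minimal in its double class under $\langle s\rangle$, and no element of $I$ lies strictly between $w'$ and $w$.

\begin{df}\label{galois}
An $\cH$-module $\cM$ is of Galois type if it has an increasing family of $R$-submodules $\cM_U$, indexed by the upper subsets of $I$, with $\cM_\emptyset=0$ and $\cM_I=\cM$, satisfying the following conditions.
\begin{description}
\item[(G1)] If $w$ is minimal in $U$, then $\gr_w=\cM_U/\cM_{U-\{w\}}$ is isomorphic to $\cO(T_w)$. Inclusions between such sets $U$ induce isomorphisms on these quotients.
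\item[(G2)] If $sw<w$, then $\cM_{U(w')}$ and $\cM_{U(w')-\{w,w'\}}$ are stable under $\cH_s$. Their quotient $\cN=\cN(s,w)$ thus sits in an exact sequence of $R$-modules
$$0\to\gr_w\to\cN\to\gr_{w'}\to0.$$
If the pair is complex, then $\gr_w$ generates $\cN$ over $\cH_s$.
\item[(G3)] Let $(s,w)$ be real, and let $t\in T_w$ satisfy $(\rho_i,\rho_{i+1})=(\sigma\nu^{-1/2},\sigma\nu^{1/2})$. Then the map of localizations $\Phi_s:\cN_{st}\to\cN_t$ is surjective if and only if $\sigma\in\cD$.
\end{description}
\end{df}

For $w\in W$ we write $\tilde w\in\mathfrak S_n$ for the corresponding permutation of blocks. The description of the Bruhat order by ranks shows that $u\geq w$ if and only if $\tilde u\geq\tilde w$. Double classes of a parabolic subgroup of $\mathfrak S_n$ are represented by their elements of minimal length. If $x$ is such an element, the set $\{x'\geq x\}$ is a union of double classes.

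\section{Double classes $Q^-\backslash G/H$ and the Schwartz space}

We identify $X$ with $\{x\in G:x\bar x=1\}$, with the action $g\cdot x=gx\bar g^{-1}$. Let $Q$ be $P$ or some $P_s$, with Levi subgroup $L$.

By \cite[\S 6]{JLR} or \cite[\S 2]{Ma}, the orbits of $Q^-$ are the sets $X_x=X\cap Q^-xQ^-$, where $x$ runs over the minimal representatives which are involutions. A union of orbits which is upward closed for the Bruhat order is open. Put $L_x=L\cap xLx^{-1}$ and $\theta(l)=x\bar lx^{-1}$. Let $Q_x^-=L_xN_x$ be the lower triangular parabolic subgroup of $L$ with Levi subgroup $L_x$.

\begin{prop}\label{orbit}
One has $r_{Q^-}C_c^\infty(X_x)\simeq i_{Q_x^-}^L\,C_c^\infty(L_x/L_x^\theta)$.
\end{prop}

\begin{proof}
Let $B$ be the stabilizer of $x$ in $Q^-$. We use three facts from \cite[\S 3]{Ma}, transported by $g\mapsto{}^tg^{-1}$. The group $B$ is the semidirect product of $L_x^\theta$ and a unipotent group. Its image in $L$ is $L_x^\theta N_x$. On $L_x^\theta$, the modulus characters satisfy $\delta_B^2=\delta_{Q^-}\delta_{Q_x^-}$.

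Integrate along the orbits of the unipotent radical of $Q^-$. This identifies the Jacquet module with the unnormalized compact induction, from $L_x^\theta N_x$ to $L$, of the character $\delta_{Q^-}^{1/2}\delta_{Q_x^-}\delta_B^{-1}=\delta_{Q_x^-}^{1/2}$. Induction in stages gives the result.
\end{proof}

\begin{thm}\label{aut}
The $\cH$-module $\cM=\Hom_G(\Pi,C_c^\infty(X))$ is of Galois type.
\end{thm}

\begin{proof}
Take first $Q=P$. For $U$ upper, let $X_U$ be the union of the orbits $X_x$ such that $x\geq\tilde w$ for some $w\in U$. It is open, and we put
$$\cM_U=\Hom_M(\Sigma,r_{P^-}C_c^\infty(X_U)).$$
The functor $\Hom_M(\Sigma,r_{P^-}-)$ is exact. If $x$ does not normalize $M$, then $r_{P^-}C_c^\infty(X_x)$ is properly induced, so it contributes nothing. The remaining $x$ are the $\tilde w$ with $w\in I$, and
$$\gr_w=\Hom_M(\Sigma,C_c^\infty(M/M^\theta)).$$

The space $M/M^\theta$ is a product. A transposition of $w$ gives a factor $GL_d(E)$ with the action $(g,g')\cdot x=gx\bar g'^{-1}$. Under the Morita equivalence defined by $\Sigma$, this twisted regular bimodule corresponds to the ring of functions on the graph of $\rho\mapsto\rho^*$. A fixed point of $w$ gives a factor $GL_d(E)/GL_d(F)$. The centre acts on it through the compact group $E^\times/F^\times$, so the cuspidal part of its Schwartz space is semisimple. This part contains each element of $\cD$ of size $d$ once, and nothing else. This proves (G1).

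Now let $sw<w$, $Q=P_s$ and $x=\tilde w'$. We have $\cM=\Hom_L(\Pi_L,r_{Q^-}C_c^\infty(X))$. The open sets $X_{U(w')}$ and $X_{U(w')}-Q^-\cdot x$ are stable under $Q^-$. They define the two submodules in (G2), which are therefore stable under $\cH_s$. Moreover
$$\cN=\Hom_L(\Pi_L,J),\qquad J=r_{Q^-}C_c^\infty(Q^-\cdot x).$$

Suppose that the pair is complex. Then $L_x=M$, so $J=i_{P^-\cap L}^L\lambda$ for a representation $\lambda$ of $M$. Conjugating by $s$ gives $J\simeq i_{P\cap L}^L\lambda^s$. In the geometric lemma for $r_{P^-\cap L}J$, the closed cell gives $\gr_{w'}$, the open cell gives $\gr_w$, and the other cells have no cuspidal part. The inclusion of the open cell $\lambda^s\to r_{P^-\cap L}J$ is the unit of the second adjunction \cite{Be}. So a quotient of $J$ in which the open cell has image zero is itself zero. Applying this to the quotient corresponding to $\cN/\cH_s\gr_w$ proves (G2).

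Suppose that the pair is real, and let $t$ be as in (G3). Now $L_x=L$ and $J=C_c^\infty(L/L^\theta)$. The map $\Phi_s:\cN_{st}\to\cN_t$ fails to be surjective exactly when $\cN$ has a simple quotient supported at $t$ alone. This simple $\cH_s$-module corresponds to the tensor product of $St(\sigma)$ and of the $\rho_j$ with $j\neq i,i+1$. As $t\in T_w$, it is a quotient of $J$ if and only if $St(\sigma)$ is distinguished, that is, if and only if $\sigma\notin\cD$.
\end{proof}

\section{Structure of the stack of flagged unitary parameters}

We keep $Q$ and $L$ as above. The stack $\cZ_Q=\cL_Q\times_\cL\cL^+$ is the part of $\Par(\hat X/(\hat Q\times\hat Q))$ lying over $\cL_L$. Let $g:\cZ_Q\to\cL_Q$ be the projection. For a coherent complex $\cG$ on $\cL_L$, proper base change and $\omega_{\cL^+}\simeq\cO$ give
\begin{equation}\label{adj}
\RHom(\Eis_Q\cG,f_*\cO)=\RHom(\alpha^*\cG,g_*\omega_{\cZ_Q}).
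\end{equation}

The orbits of $\hat Q\times\hat Q$ on $\hat X$ are the sets $C_x=\hat Q\,x\,{}^t\hat Q$, where $x$ runs over the minimal representatives. The closure of $C_x$ is the union of the $C_{x'}$ with $x'\geq x$. Transposition takes $C_x$ to $C_{x^{-1}}$, so only involutions give nonempty strata in $\cZ_Q$. If $A_x$ is the stabilizer of an involution $x$, the stratum $\cZ_{Q,x}$ is the part of $\Par(pt/A_x)$ lying over $\cL_L$. In particular its dualizing complex is trivial.

For a locally closed union of orbits $C$, let $\Gamma_C$ denote local cohomology along the corresponding substack of $\cZ_Q$. We put
$$R_C^Q(\cG)=\RHom(\alpha^*\cG,g_*\Gamma_C\,\omega_{\cZ_Q}).$$
These complexes satisfy excision in $C$. For $Q=P_s$, base change along $\cL_P\to\cL_Q$ gives
\begin{equation}\label{trans}
R^Q_C(\cS_L)=R_C^P(\cO).
\end{equation}

Suppose that $x$ normalizes the Levi subgroup $\hat L$ of $\hat Q$. Then $x$ permutes the blocks of $\hat L$, and the stabilizer of $x$ in $\hat L\times\hat L$ is a Levi subgroup of $A_x$. Let $f_x:\cL_x^+\to\cL_L$ be its stack of parameters over $\cL_L$. It classifies parameters of $L$ with a conjugate duality between any two blocks exchanged by $x$, and a conjugate-orthogonal form on each fixed block.

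\begin{prop}\label{weights}
Let $x$ be an involution normalizing $\hat L$. Let $\cG$ be a coherent complex on $\cL_L$ on which the centre of $\hat L$ acts trivially. Then the map $\cO\simeq\omega_{\cZ_{Q,x}}\to\Gamma_{C_x}\omega_{\cZ_Q}$ induces an isomorphism, natural in $\cG$,
$$\RHom(\cG,f_{x*}\cO)\simeq R^Q_{C_x}(\cG).$$
\end{prop}

\begin{proof}
Resolving $\cG$, we may assume that it is a vector bundle. Let $\gamma$ be the central cocharacter of $\hat L$ with exponent $a-x(a)$ on the block $a$. The pair $(\gamma,\gamma)$ fixes $x$ and is Galois invariant. On the matrix block $(a,b)$ its weight is
$$(a-b)-(x(a)-x(b)).$$
The nilradical $\mathfrak u$ of the Lie algebra of $A_x$ consists of the blocks with $a>b$ and $x(a)<x(b)$. Its weights are positive. The normal space $\mathfrak n$ to $C_x$ at $x$ consists of the blocks with $a<b$ and $x(a)>x(b)$. Its weights are negative.

The normal complex of $\cZ_{Q,x}$ in $\cZ_Q$ is $\mathcal V=R\Gamma(WD_F,\mathfrak n)$. It is perfect, with amplitude in $[0,2]$. By deformation to the normal bundle \cite[Vol.~II, Ch.~9]{GR}, the complex $\Gamma_{C_x}\omega_{\cZ_Q}$ has an exhaustive increasing filtration with graded pieces the direct images of
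$$\mathrm{Sym}^k\mathcal V\otimes\omega_{\cZ_{Q,x}}\simeq\mathrm{Sym}^k\mathcal V,\qquad k\geq0.$$
They are uniformly bounded below, so cohomology commutes with the colimit.

Now push forward along $\cZ_{Q,x}\to\cL_x^+$. The relative tangent complex is $R\Gamma(WD_F,\mathfrak u)[1]$, and the direct image of $\cO$ is built from the symmetric powers of its dual. So this direct image is $\cO$ in weight zero, and all its other weights are negative. For $k>0$, the complex $\mathrm{Sym}^k\mathcal V$ is filtered by pullbacks of complexes of negative weight on $\cL_x^+$. Its direct image therefore has only negative weights.

The bundle $f_x^*\cG$ has weight zero. As $\gamma$ is central, there are no morphisms between complexes of different weights on $\cL_x^+$. Only the weight zero part of the term $k=0$ remains, and it gives $\RHom(f_x^*\cG,\cO)$.
\end{proof}

\begin{thm}\label{spec}
The complex $\cM=\RHom(\cS,f_*\cO)$ is concentrated in degree zero, and it is an $\cH$-module of Galois type.
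\end{thm}

\begin{proof}
\emph{Condition (G1).} Take $Q=P$ and $\cG=\cO$ in (\ref{adj}). If $x$ does not normalize $\hat M$, the image of $A_x$ in the first factor $\hat M$ is a proper parabolic subgroup. The graded pieces of our flags are irreducible, so the stratum is empty. If $x=\tilde w$, Proposition \ref{weights} gives $R^P_{C_x}(\cO)=R\Gamma(\cL_x^+,\cO)$. By Theorem \ref{ds}, the reduced stack $\cL_x^+$ is a gerbe over $T_w$, under a product of groups $\mathbb G_m$ and $\mu_2$. Hence this complex is $\cO(T_w)$, in degree zero.

For $U$ upper, let $C(U)$ be the union of the closures of the $C_{\tilde w}$ with $w\in U$. We put $\cM_U=R^P_{C(U)}(\cO)$. Excision shows that these complexes are in degree zero, that they embed in $\cM$, and that they satisfy (G1). Note that any trivializing section of $\omega_{\cZ_{P,\tilde w}}$ gives a generator of $\gr_w$.

\emph{Condition (G2).} Let $sw<w$, $Q=P_s$ and $x=\tilde w'$, and let $C$ be the orbit of $x$ under $\hat Q\times\hat Q$. By (\ref{trans}), the two submodules in (G2) are $R^Q_{\overline C}(\cS_L)$ and $R^Q_{\overline C-C}(\cS_L)$. So they are stable under $\cH_s$, and $\cN=R^Q_C(\cS_L)$.

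Suppose that the pair is complex. The stabilizer of $\tilde w$ in $\hat P\times\hat P$ is made of the blocks $(a,b)$ with $a\geq b$ and $w(a)\leq w(b)$. Replacing $\hat P$ by $\hat Q$ could only add the blocks $(i,i+1)$ and $(w(i+1),w(i))$. Neither is added, because $w(i)>w(i+1)$ and $w(i)\neq i+1$. Hence the projection $h:\cZ_P\to\cZ_Q$ maps $\cZ_{P,\tilde w}$ isomorphically onto $\cZ_{Q,x}$. On the other hand, $\cZ_{P,\tilde w'}$ is open in the derived inverse image $h^{-1}(\cZ_{Q,x})$, since the orbit of $\tilde w'$ under $\hat P\times\hat P$ is open in $C$.

Let $e\in\cH_s$ be the composite $\cS_L\to\cO_{\cL_L}\to\cS_L$ of the trace map and the unit map. The trace is defined using the trivializations of the dualizing complexes, which also identify $h^*$ with $h^!$. The element $e$ acts on $\cN$ by direct image along $h$, followed by pullback along $h$.

Start from a trivializing section of $\omega_{\cZ_{P,\tilde w}}$. Its direct image is the class of a trivializing section of $\omega_{\cZ_{Q,x}}$. The pullback of the latter restricts to a trivializing section on the open part $\cZ_{P,\tilde w'}$. So $e$ takes a generator of $\gr_w$ to a lift of a generator of $\gr_{w'}$. This proves (G2).

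\emph{Condition (G3).} Suppose that the pair is real. Then $x$ normalizes $\hat L$, and Proposition \ref{weights} gives an isomorphism of $\cH_s$-modules
$$\cN\simeq\RHom(\cS_L,f_{x*}\cO).$$
We work \'etale locally near the common image of $t$ and $st$ in $T/\langle s\rangle$. There the representation of the Weil group on the merged block splits as $V_1\oplus V_2$, where $V_1$ and $V_2$ deform $\varphi_{\sigma\nu^{-1/2}}$ and $\varphi_{\sigma\nu^{1/2}}$. The operator $N$ maps $V_1$ to $V_2$ and kills $V_2$.

The Weil--Deligne cohomology of $\Hom(V_2,V_1)$ vanishes. So the stack of flags with subrepresentation $V_2$ maps isomorphically to $\cL_L$, and the stack of flags with subrepresentation $V_1$ is the smooth closed substack $N=0$. The summands of $\cS_L$ at $t$ and at $st$ are therefore $\cO$ and $\cO/(N)$.

Here $\delta_s$ is invertible, so $\Phi_s$ generates the $R$-module of morphisms from the first summand to the second. The quotient map also generates it. Up to a unit, $\Phi_s:\cN_{st}\to\cN_t$ is thus the inclusion of the annihilator of $N$ in the ring of functions on $\cL_x^+$. It is surjective exactly when $N=0$ on our neighbourhood in $\cL_x^+$. This stack is reduced, so the condition can be tested on points. The only possible merged block with $N\neq0$ is $\varphi_{St(\sigma)}$, and it is conjugate-orthogonal exactly when $\sigma\notin\cD$. This proves (G3).
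\end{proof}

\section{The Schwartz space and the $L$-sheaf}

\begin{thm}\label{main}
For every complex $\pi$ of smooth representations of $G$ there is an isomorphism, natural in $\pi$,
$$\RHom_{\cL}\big(\A(\pi),f_*\cO_{\cL^+}\big)\simeq \RHom_G\big(\pi,C_c^\infty(X)\big).$$
\end{thm}

We may assume that $\pi$ lies in our block. The two sides are then $\RHom_\cH(\Hom_G(\Pi,\pi),\cM)$, where $\cM$ is the module of Theorem \ref{spec} on the left and that of Theorem \ref{aut} on the right. So Theorem \ref{main} follows from the next statement.

\begin{thm}\label{unique}
Any two $\cH$-modules of Galois type are isomorphic.
\end{thm}

We record two consequences before giving the proof.

\begin{cor}
Let $\pi$ be irreducible, with $m$ factors in its cuspidal support, and let $\pi^\dagger$ be the Zelevinsky dual of $\pi^\vee$. Then $\Ext^j_H(\pi,\C)$ is dual to $\Ext^{m-j}_\cL(\A(\pi^\dagger),f_*\cO_{\cL^+})$ for all $j$.
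\end{cor}

\begin{proof}
The representation $\pi$ is perfect and $\RHom_G(\pi,C_c^\infty(G))\simeq\pi^\dagger[-m]$, see \cite{SS}. Hence $\RHom_G(\pi^\dagger,C_c^\infty(X))[m]$ is the derived tensor product of $\pi$ and $C_c^\infty(X)$ over $G$. By Shapiro's lemma it computes the homology of $H$ with coefficients in $\pi$, whose dual is $\Ext^\bullet_H(\pi,\C)$.
\end{proof}

\begin{cor}\label{depth}
Consider the Bernstein block of $\rho\times\dots\times\rho$ ($m$ factors), where $\rho$ is cuspidal and conjugate self-dual. As a module over the affine Hecke algebra, the corresponding component of $C_c^\infty(X)$ depends only on $m$, on the parameter of this algebra, and on the number ($0$, $1$ or $2$) of distinguished unramified twists of $\rho$.
\end{cor}

\begin{proof}
Let $\fc$ be the class of $\rho$. We can choose $\xi$ so that $*$ becomes inversion and $\cD\cap\fc$ becomes $\emptyset$, $\{1\}$ or $\{\pm1\}$. Definition \ref{galois} then involves only $m$, $q_\fc$ and this set.
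\end{proof}

\subsection*{Proof of Theorem \ref{unique}}

Let $\cM$ be of Galois type. For $t\in\bigcup_wT_w$, let $S(t)$ be the set of $\sigma\in\cD$ which occur an odd number of times in $t$. This function is $W$-invariant, and it is constant on each component of each $T_w$. So $R^W$ splits $\cM$, with its filtration, into summands indexed by the values of $S(t)$. We fix a value $S$, replace $\cM$ by the corresponding summand, and keep only the corresponding components of the $T_w$.

We call a component of $T_w$ principal if $w$ has exactly $|S|$ fixed points. On any other component, two fixed points of $w$ carry the same cuspidal representation.

Let $w_S$ be the involution which, in each factor of $W$, fixes as many middle points as $S$ has elements of that size, and reverses the order of the other points. Choose an ordering of $S$ compatible with sizes. Let $Y\subset T_{w_S}$ be the locus where the fixed points carry the elements of $S$ in this order. Let $W_Y$ be the group of elements of $W$ which commute with $w_S$ and fix each of its fixed points. It is a product of groups of signed permutations, and it acts on $Y$. The generic points of the principal components form the $W$-orbit $\Xi$ of the generic points of $Y$.

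\begin{LM}\label{torsion}
The module $\cM$ embeds in $\bigoplus_{\eta\in\Xi}\cM_\eta$.
\end{LM}

\begin{proof}
By (G1), an associated point $\eta$ of the $R$-module $\cM$ is the generic point of a component of some $T_w$. Suppose that this component is not principal. Let $\cM^0$ be the $\cH$-submodule of elements supported on the closure of $W\eta$. Then $\cM^0_\eta\neq0$. Its length is at most one, because $\eta$ is a generic point of $T_u$ only for $u=w$.

No two coordinates of $\eta$ are linked. So the operators $\Phi_s$ show that $\cM^0_{\eta'}$ has length one for every $\eta'\in W\eta$. Two coordinates of $\eta$ are equal, so we can choose $\eta'$ with $\rho_i=\rho_{i+1}$. For $s=(i,i+1)$, the module $\cM^0_{\eta'}$ is then a nonzero $\cH_s$-module killed by $\delta_s$. This contradicts Lemma \ref{hecke}.
\end{proof}

Among the involutions which contribute to our summand, $w_S$ has maximal length. Indeed, each of them has at least as many fixed points as $w_S$ in each factor, and two fixed points never form an inversion. So $\gr_{w_S}$ is a submodule of $\cM$. Let $v$ be a generator of its direct summand $\cO(Y)$.

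\begin{LM}\label{cyclic}
One has $\cM=\cH v$.
\end{LM}

\begin{proof}
Let $B_u$ be the image of $\cM_{U(u)}$ in $\cM/\cH v$. If $\cM\neq\cH v$, choose $u$ of maximal length with $B_u\neq0$. By (G1), $B_u$ is a quotient of $\gr_u$.

Let $s=(i,i+1)$ satisfy $u(i)<u(i+1)$. Suppose that $u$ does not fix both $i$ and $i+1$. Then $(s,sus)$ is a complex pair. By (G2), $\cM_{U(u)}$ is generated over $\cH_s$ by $\cM_{U(u)-\{u\}}$, so $B_u=0$. Hence, in each factor, $u$ increases only between two consecutive fixed points. It follows that the fixed points of $u$ form a middle interval, and that $u$ reverses the order of the other points.

If $s$ exchanges two fixed points of $u$, then $(s,su)$ is a real pair, so $B_u$ is stable under $\cH_s$. The operator $\Phi_s$ is invertible on $B_u$, since elements of $\cD$ are never linked. So the set of components of $T_u$ on which $B_u$ is nonzero is stable under permuting the fixed points within each factor.

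By Lemma \ref{hecke}(1), $B_u$ vanishes on the components where two adjacent fixed points carry the same representation. It therefore vanishes on all the components which are not principal. Thus $u=w_S$, and $B_u$ is nonzero somewhere on $Y$. This contradicts the choice of $v$.
\end{proof}

At a point of $\Xi$, no two coordinates are equal or linked. So the localization of $\cH$ along $\Xi$ is the crossed product of that of $R$ with $W$. Each $\cM_\eta$ is a line over the residue field of $\eta$. An element of $W$ which takes one generic point of $Y$ to another lies in $W_Y$. Hence the $\cH$-module $\bigoplus_\Xi\cM_\eta$, with its vector $v$, is determined by the cocycle $(c_u)$ of invertible rational functions on $Y$ defined by
$$u\,v=c_u\,v,\qquad u\in W_Y.$$
Let $\cM'$ be a second module of Galois type, with vector $v'$ and cocycle $(c'_u)$. Put $\kappa_u=c_u/c'_u$.

\begin{LM}\label{cocycle}
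For each simple reflection $u$ of $W_Y$, the function $\kappa_u$ is a unit of $\cO(Y)$, equal to $1$ on the fixed locus of $u$.
\end{LM}

\begin{proof}
We view generators of $\gr_w$, on principal components, as elements of the stalks at the points of $\Xi$. If $(s,w)$ is complex and $e$ generates $\gr_w$, then $\cN=Re+R\tau_se$ by (G2). Hence
\begin{equation}\label{step}
\delta_s^{-1}\Phi_se\ \text{ generates }\ \gr_{sws}.
\end{equation}
There are two kinds of simple reflections in $W_Y$.

\medskip
\textbf{1. Exchange of two transpositions.} Here $u=ss'$, where $s=(i,i+1)$ lies to the left of the middle interval of a factor, and $s'=w_Ssw_S$. Both $(s,w_S)$ and $(s',w_S)$ are complex, and $sw_Ss=s'w_Ss'$. By (\ref{step}),
$$\delta_s^{-1}\Phi_sv=h\,\delta_{s'}^{-1}\Phi_{s'}v$$
for a unit $h$ on $sY=s'Y$. If $h'$ is the unit attached to $\cM'$, then $\kappa_u=s(h'/h)$. So $\kappa_u$ is a unit.

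Let $\zeta$ be a generic point of the fixed locus $\{\rho_i=\rho_{i+1}\}$ of $u$ in $Y$. The only involutions $w$ with $\zeta\in T_w$ are $w_S$ and $sw_Ss$. Lifting $h$ to $R_\zeta$, we get $\tau_sv-h\tau_{s'}v\in R_\zeta v$. Take the stalk at the generic point of $Y$. It shows that $h\delta_{s'}^{-1}-\delta_s^{-1}$ is regular on $Y$ at $\zeta$. Both $\delta_s$ and $\delta_{s'}$ are uniformizers of $Y$ at $\zeta$. So $h(\zeta)$ is the value at $\zeta$ of $(\delta_{s'}/\delta_s)|_Y$, and the same is true of $h'(\zeta)$. Thus $\kappa_u(\zeta)=1$.

\medskip
\textbf{2. The innermost transposition.} Here $u$ is the innermost transposition of $w_S$ in some factor. Move its left end across the middle interval, one step at a time. Each step is a complex pair. We obtain $z\in W$ such that $w=zw_Sz^{-1}$ contains the transposition $s=zuz^{-1}=(i,i+1)$.

By (\ref{step}), the modules $\gr_w$ and $\gr'_w$ have generators $e=b\,zv$ and $e'=b\,zv'$ on $zY$, with the same rational function $b$. Let $\cN=\cN(s,w)$. The image of $\Phi_se$ in $\gr_{sw}$ is supported on $T_w\cap T_{sw}$, hence on the components of $T_{sw}$ where $\delta_s=0$. Since $\Phi_se=e+\delta_s\tau_se$, this image is zero. So
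$$\Phi_se=ae,\qquad a\in\cO(zY),\qquad a\,s(a)=\Phi_s^2|_{zY}.$$
Define $a'$ in the same way. Then $z(\kappa_u)=a/a'$.

The zeros of $\Phi_s^2$ on $zY$ are simple. They are the divisors $\rho_i=\sigma\nu^{\pm1/2}$ with $\sigma=\sigma^*$. For each $\sigma$, the function $a$ vanishes on exactly one of these two divisors, and (G3) says which one. The same holds for $a'$, so $a/a'$ is a unit.

Let $\zeta$ be a generic point of the fixed locus of $s$ in $zY$. There $\rho_i=\rho_{i+1}=\sigma=\sigma^*$, and $a(\zeta)^2=1$. If $\sigma\notin\cD$, then $\cN_\zeta=R_\zeta e$. The relation $(a-1)e=\delta_s\tau_se$ gives $a(\zeta)=1$.

If $\sigma\in\cD$, then $\cN_\zeta/R_\zeta e$ has length one, and we claim that $a(\zeta)=-1$. The largest submodule of finite length of $\cN_\zeta$ is stable under $\cH_s$. It meets $R_\zeta e$ trivially, so its length is at most one. By Lemma \ref{hecke}(1) it is zero. Suppose that $a(\zeta)=1$. Then $a-1=\delta_sa_1$ with $a_1$ regular at $\zeta$ on $zY$. The element $\tau_se-a_1e$ is killed by $\delta_s$, so it generates a module of finite length, and it is zero. Thus $R_\zeta e$ is stable under $\cH_s$. The quotient is an $\cH_s$-module of length one killed by $\delta_s$, which is impossible.

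In both cases $a(\zeta)$ depends only on $\sigma$. Hence $a(\zeta)=a'(\zeta)$.
\end{proof}

We can now conclude. By Lemma \ref{cocycle}, $\kappa$ is a cocycle of $W_Y$ with values in $\cO(Y)^\times$. It defines a $W_Y$-equivariant structure on the trivial line bundle of $Y$. The stabilizer of a point of $Y$ is a product of symmetric groups and groups of signed permutations, generated by conjugates of simple reflections. By Lemma \ref{cocycle} it acts trivially on the fibre. So the bundle descends to $Y/W_Y$.

This quotient is a product of symmetric powers of the curves $(\fc\cup\fc^*)/*$. Each such curve is a multiplicative group or an affine line, so $Y/W_Y$ has trivial Picard group. Therefore $\kappa$ is a coboundary. After multiplying $v'$ by a unit of $\cO(Y)$, we have $c_u=c'_u$ for all $u$.

We obtain an isomorphism of $\cH$-modules $\bigoplus_\Xi\cM_\eta\simeq\bigoplus_\Xi\cM'_\eta$ taking $v$ to $v'$. By Lemmas \ref{torsion} and \ref{cyclic}, it restricts to an isomorphism $\cM\simeq\cM'$. This proves Theorem \ref{unique}, and with it Theorem \ref{main}. \qed

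\end{document}
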